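\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\BR}{\operatorname{BR}}
\newcommand{\mBR}{m^{\BR}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ba}{\backslash}

\begin{document}
\title[Ergodicity of unipotent flows]{A short proof of the ergodicity of unipotent flows for the Burger-Roblin measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mohammadi and Oh proved that the unipotent flow on the frame bundle of a convex cocompact hyperbolic $3$-manifold with critical exponent $\delta>1$ is ergodic for the Burger-Roblin measure. We give a short proof, by averaging a spectral estimate over the directions in a horosphere. The argument also gives ergodicity for Zariski dense convex cocompact groups with $\delta=1$, and for all groups of divergence type with $\delta>1$.
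\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the one-parameter unipotent flow on the frame bundle of a hyperbolic $3$-manifold. When the manifold is convex cocompact and its critical exponent $\delta$ is larger than one, Mohammadi and Oh \cite{MO} showed that this flow is ergodic for the Burger-Roblin measure. Our purpose is to give a short proof of their theorem. It comes down to one application of the Cauchy-Schwarz inequality, in which the two factors have sizes $T^{2-\delta}$ and $T^{-1}$.

\medskip

We first fix notation. The group $G=\operatorname{PSL}_2(\C)$ acts on the upper half-space $\bH^3$ and on its boundary $\hat\C=\C\cup\{\infty\}$. Let $\G<G$ be a discrete subgroup which is non-elementary, i.e., not virtually abelian. Denote its limit set by $\Lambda$ and its critical exponent by $\delta$, and put $X=\G\ba G$. The group $\G$ is \emph{convex cocompact} if it acts cocompactly on the convex hull of $\Lambda$. Set
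\[
a_s=\begin{pmatrix} e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\quad
m_\theta=\begin{pmatrix} e^{i\theta/2}&0\\0&e^{-i\theta/2}\end{pmatrix},\quad
n_z=\begin{pmatrix}1&0\\z&1\end{pmatrix}
\]
for $s,\theta\in\R$ and $z\in\C$, and let $A$, $M$, $N$ be the corresponding subgroups. The unipotent flow is the right action on $X$ of
\[
U=\{u_t:=n_t : t\in\R\}<N .
\]

\medskip
\noindent{\bf The BR measure.}
Let $K=\operatorname{PSU}_2$, and let $o\in\bH^3$ be its fixed point. Let $\nu$ be the Patterson-Sullivan measure of $\G$ based at $o$. The map $k\mapsto k(0)$ identifies $K/M$ with $\hat\C$, so we may also view $\nu$ as a right $M$-invariant measure on $K$. The formula
\begin{equation}\label{e:br}
\tilde m^{\BR}(\psi)=\int \psi(ka_sn_z)\,e^{-\delta s}\,d\nu(k)\,ds\,dz,\qquad \psi\in C_c(G),
\end{equation}
defines a left $\G$-invariant measure on $G$. The locally finite measure $\mBR$ which it induces on $X$ is the Burger-Roblin measure, or BR measure (\cite{Bu}, \cite{Ro}).

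\begin{thm}[Mohammadi-Oh]\label{main}
Let $\G<G$ be a non-elementary convex cocompact subgroup with $\delta>1$. Then every $U$-invariant Borel subset of $X$ is null or conull for $\mBR$.
\end{thm}

For $\delta=2$ this is a case of Moore's theorem \cite{Mo}; for $\delta<2$ the measure is infinite. The proof in \cite{MO} compares nearby orbits using polynomial divergence. It rests on a window theorem for Hopf averages, which is obtained from the mixing of the frame flow, energy estimates and the $L^2$-convergence of projected conditional measures. Maucourant and Schapira \cite{MS} found a simpler proof, valid in all dimensions for Zariski dense groups with finite Bowen-Margulis-Sullivan (BMS) measure. They transfer the problem to the BMS measure by Marstrand's projection theorem. They then combine the mixing of the frame flow with a measure on pairs of frames in a common $U$-orbit, whose marginals are controlled by Marstrand's theorem and a maximal inequality.

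Our proof needs no BMS measure, mixing, conditional measures, projection theorem or pointwise ergodic theorem. Section \ref{s:main} shows that $U$-invariant functions are $N$-invariant. Theorem \ref{main} then follows, as in \cite{MO}, from the $N$-ergodicity of $\mBR$, which is due to Winter \cite{Wi}. So as not to depend on that theorem, we prove the case we need directly in Section \ref{s:N}.

\medskip

The method gives somewhat more. The following is proved in Section \ref{s:more}, which plays no part in the proof of Theorem \ref{main}.

\begin{thm}\label{more}
The $U$-flow on $(X,\mBR)$ is ergodic in each of the following cases:
\begin{enumerate}
\item $\G$ is convex cocompact and Zariski dense in the real algebraic group $G$, and $\delta=1$;
\item $\delta>1$ and $\G$ is of divergence type, i.e., $\sum_{\gamma\in\G}e^{-\delta d(o,\gamma o)}=\infty$.
\end{enumerate}
\end{thm}

Dufloux \cite{Du} proved recurrence in the critical case and recorded ergodicity as an open question; part (1) answers it in dimension three. The journal version of \cite{MO} asserts that the flow is not ergodic for $\delta\le1$. That assertion is absent from the arXiv version which we follow, and part (1) shows that it fails at $\delta=1$. For Zariski dense convex cocompact groups with $\delta<1$, the flow is indeed not ergodic \cite{MS}. Part (2) allows the BMS measure to be infinite.

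\medskip

To explain the proof of Theorem \ref{main}, suppose first that the measure is finite. Pugh and Shub \cite{PS} showed by spectral theory that an ergodic action of $N\simeq\R^2$ is then ergodic in almost every direction. The group $M$ preserves the measure and rotates the directions, so every direction is ergodic.

For an infinite measure this reasoning breaks down. An invariant function $f$ need not belong to $L^2$, so the decay of ergodic averages in $L^2$ says nothing about it. What is needed is decay in $L^1$. We get it from an $L^2$-rate which beats the size of the support. Let $\psi\in C_c(X)$ and $n\in N$, and average the coboundary $\psi(xn)-\psi(x)$ along a segment of length $2T$ in some direction of $N$. Then:
\begin{itemize}
\item the average is supported on a set of measure $O(T^{2-\delta})$, by the scaling of $\mBR$ under $A$;
\item its squared $L^2$-norm is $O(T^{-1})$ in the mean over directions. This holds in any unitary representation of $\R^2$.
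\end{itemize}
Hence its squared $L^1$-norm is $O(T^{1-\delta})$ in the mean. For $\delta>1$, this forces $f$ to annihilate all such coboundaries, that is, to be $N$-invariant.

Several ingredients have precedents. Reducing $U$-ergodicity to $N$-invariance is the plan of \cite{MO}, where it is credited to Margulis in finite volume. The use of $M$ to pass from almost every direction to a given one appears in \cite{MO} and \cite{Du}. The average over directions in Lemma \ref{key} is the computation behind Kaufman's proof \cite{Ka} of Marstrand's theorem, applied here to a spectral measure. The growth rate in Lemma \ref{growth} is the wandering rate of infinite ergodic theory \cite{Aa}.

\section{Scaling and growth properties of the BR measure}\label{s:br}

\subsection{The PS measure}\label{s:ps}
The measure $\nu$ is finite, has support $\Lambda$, and satisfies
\begin{equation}\label{e:conf}
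\nu(\gamma E)=\int_E\|\gamma'\|^\delta\,d\nu\qquad(\gamma\in\G,\ E\subset\hat\C\text{ Borel}),
\end{equation}
where $\|\gamma'\|$ is the norm of the derivative in the spherical metric. A point $\xi\in\Lambda$ is \emph{radial} if a geodesic ray toward $\xi$ returns to some compact subset of $\G\ba\bH^3$ at arbitrarily large times. If $\G$ is convex cocompact, then every point of $\Lambda$ is radial, $\nu$ has no atoms, and the Hausdorff dimension $\dim\Lambda$ equals $\delta$ \cite{Su}.

\subsection{Invariance and scaling}
For $g\in G$, put $g^+=g(\infty)$ and $g^-=g(0)$. We have
\begin{equation}\label{e:conj}
a_{-s}n_za_s=n_{e^sz}\quad\text{and}\quad m_\theta^{-1}n_zm_\theta=n_{e^{i\theta}z}.
\end{equation}
It follows from \eqref{e:br} and \eqref{e:conj} that $\mBR$ is invariant under $M$ and $N$, and that
\begin{equation}\label{e:scale}
\mBR(Ea_s)=e^{(2-\delta)s}\,\mBR(E)
\end{equation}
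for every Borel set $E\subset X$. Also $\mBR$ is carried by the closed $MAN$-invariant set $\Omega_{\BR}:=\{\G g: g^-\in\Lambda\}$.

Write $U_T=\{u_t:|t|\le T\}$, so that $U_{e^s}=a_{-s}U_1a_s$.

\begin{lem}\label{growth}
Let $\G$ be convex cocompact and let $B\subset X$ be compact. There is $C>0$ such that
\[
\mBR(BU_T)\le C\,T^{2-\delta}\quad\text{for all }T\ge1 .
\]
\end{lem}

\begin{proof}
We may assume $B\subset\Omega_{\BR}$. For $\G g\in B$, the geodesic ray $\{ga_{-s}o:s\ge0\}$ ends at $g^-\in\Lambda$, so its distance to the convex hull of $\Lambda$ does not increase. Hence the sets $Ba_{-s}$, $s\ge0$, all lie in one compact set $Q\subset X$. For $T=e^s$ we get $BU_T=Ba_{-s}U_1a_s\subset QU_1a_s$. By \eqref{e:scale}, we may take $C=\mBR(QU_1)$.
\end{proof}

\subsection{Ergodicity for $N$}
Call a Borel function $f$ on $X$ \emph{$N$-invariant} if for each $n\in N$ we have $f(xn)=f(x)$ for $\mBR$-a.e.\ $x$.

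\begin{thm}[Winter \cite{Wi}]\label{Nerg}
Let $\G$ be convex cocompact, and suppose that $\delta>1$ or, more generally, that $\G$ is Zariski dense. Then every bounded $N$-invariant Borel function on $X$ is constant $\mBR$-a.e.
\end{thm}

The case $\delta>1$ is proved in Section \ref{s:N}.

\section{Directional averages and ergodicity of BR for $\delta>1$}\label{s:main}

\subsection{Key lemma on directional averages}
We write $z\cdot\eta$ for the Euclidean inner product on $\C=\R^2$.

\begin{lem}[Key Lemma]\label{key}
Let $\pi$ be a strongly continuous unitary representation of the additive group $\C$. For a vector $\psi$, $w\in\C$ and $T>0$, set
\[
\phi=\pi(w)\psi-\psi\quad\text{and}\quad
\phi_{\theta,T}=\frac1{2T}\int_{-T}^T\pi(te^{i\theta})\phi\,dt .
\]
Then
\[
\frac1{2\pi}\int_0^{2\pi}\|\phi_{\theta,T}\|^2\,d\theta\le\frac{4|w|\,\|\psi\|^2}{T}.
\]
\end{lem}

\begin{proof}
By Bochner's theorem, there is a positive measure $\sigma$ on $\C$ of mass $\|\psi\|^2$ with $\langle\pi(z)\psi,\psi\rangle=\int e^{iz\cdot\eta}\,d\sigma(\eta)$. Expanding the square gives
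\begin{equation}\label{e:spec}
\|\phi_{\theta,T}\|^2=\int|e^{iw\cdot\eta}-1|^2\,S(Te^{i\theta}\cdot\eta)\,d\sigma(\eta),
\quad\text{where } S(y)=\frac{\sin^2y}{y^2}.
\end{equation}
The point $\eta=0$ contributes nothing. For $\eta\ne0$, put $R=T|\eta|$. Since $S(y)\le\min(1,y^{-2})$ and $\sin\theta\ge2\theta/\pi$ on $[0,\pi/2]$,
\begin{align*}
\frac1{2\pi}\int_0^{2\pi}S(Te^{i\theta}\cdot\eta)\,d\theta
&=\frac2\pi\int_0^{\pi/2}S(R\sin\theta)\,d\theta\\
&\le\frac1R\int_0^\infty\min(1,y^{-2})\,dy=\frac2{T|\eta|}.
\end{align*}
On the other hand, $|e^{iw\cdot\eta}-1|^2\le2|w||\eta|$. The product of these two bounds is $4|w|/T$, so averaging \eqref{e:spec} over $\theta$ proves the lemma.
\end{proof}

\subsection{From $U$-invariance to $N$-invariance}
In the next proposition, $\G$ is any non-elementary discrete subgroup. We use only that $\mBR$ is locally finite and $MN$-invariant.

\begin{prop}\label{inv}
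Suppose that
\begin{equation}\label{e:sub}
\mBR(BU_T)=o(T)\quad\text{as }T\to\infty,\ \text{ for every compact }B\subset X .
\end{equation}
Then every bounded $U$-invariant Borel function $f$ on $X$ is $N$-invariant.
\end{prop}

\begin{proof}
Assume $|f|\le1$, and fix $w\in\C$ and $\psi\in C_c(X)$. We use the notation of Lemma \ref{key} for the representation $(\pi(z)\psi)(x)=\psi(xn_z)$ on $L^2(X,\mBR)$. Let $B$ be a compact $M$-invariant set containing the support of $\phi$, and put
\[
I(\theta):=\int f(x)\,\phi(xm_\theta)\,d\mBR(x)=\int f(xm_\theta^{-1})\,\phi(x)\,d\mBR(x).
\]
The first expression shows that $I$ is continuous.

By \eqref{e:conj}, the function $x\mapsto f(xm_\theta^{-1})$ is invariant under $n_{te^{i\theta}}=m_\theta^{-1}u_tm_\theta$ for all $t\in\R$. So is $\mBR$. Hence for every $T>0$,
\[
I(\theta)=\int f(xm_\theta^{-1})\,\phi_{\theta,T}(x)\,d\mBR(x).
\]
The function $\phi_{\theta,T}$ vanishes outside $Bm_\theta^{-1}U_Tm_\theta=BU_Tm_\theta$, a set of measure $\mBR(BU_T)$. By the Cauchy-Schwarz inequality,
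\[
|I(\theta)|^2\le\mBR(BU_T)\,\|\phi_{\theta,T}\|_2^2 .
\]
The Key Lemma now gives
\[
\frac1{2\pi}\int_0^{2\pi}|I(\theta)|^2\,d\theta\le4|w|\,\|\psi\|_2^2\;\frac{\mBR(BU_T)}T .
\]
Letting $T\to\infty$, we find that the continuous function $I$ vanishes identically. In particular,
\[
0=I(0)=\int\bigl(f(xn_{-w})-f(x)\bigr)\,\psi(x)\,d\mBR(x).
\]
As $\psi$ and $w$ are arbitrary, $f$ is $N$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $2-\delta<1$, Lemma \ref{growth} implies \eqref{e:sub}. By Proposition \ref{inv}, the characteristic function of a $U$-invariant Borel set is $N$-invariant. By Theorem \ref{Nerg}, it is constant a.e.
\end{proof}

\section{A direct proof of $N$-ergodicity for $\delta>1$}\label{s:N}

In this section we prove Theorem \ref{Nerg} for $\delta>1$. Besides \eqref{e:conf}, we use only the following consequences of Section \ref{s:ps}:
\begin{equation}\label{e:hyp}
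\nu\text{ has no atoms},\quad \nu\text{-a.e.\ point is radial},\quad\text{and}\quad\dim\Lambda>1 .
\end{equation}
The argument is a form of Schmidt's method of essential values \cite{Sc}, which was applied to horospherical foliations in \cite{Ro} and \cite{LO}. It is combined with the classical device of magnifying at a radial density point, as in \cite{Su}.

For $\xi\in\C$ and $\lambda\in\C^*$, let $b_{\xi,\lambda}\in G$ be the map $z\mapsto\xi+\lambda z$. Let $D(\xi,r)$ denote the closed Euclidean disc of center $\xi$ and radius $r$.

\begin{lem}\label{zoom}
Let $\xi\in\C$ be a radial limit point. There exist $g\in G$, $\gamma_k\in\G$ and positive numbers $r_k\to0$ such that $h_k:=\gamma_kg$ satisfies $b_{\xi,r_k}^{-1}h_k\to e$. In particular, locally uniformly for $z\in\C$,
\[
(h_k(z)-\xi)/r_k\to z\quad\text{and}\quad h_k'(z)/r_k\to1 .
\]
\end{lem}

\begin{proof}
As $r\downarrow0$, the point $b_{\xi,r}o$ travels along a geodesic toward $\xi$. So there are $r_k\to0$ and $\gamma_k\in\G$ for which $\gamma_k^{-1}b_{\xi,r_k}$ converges. Let $g$ be the limit.
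\end{proof}

\begin{proof}[Proof of Theorem \ref{Nerg} for $\delta>1$]
Every $g\in G$ with $g(0)\ne\infty$ is uniquely of the form $b_{\xi,\lambda}n_z$, and then $\xi=g(0)$ and $\lambda=g'(0)$. In these coordinates, $\tilde m^{\BR}$ is equivalent to the product of $\nu$ with the Haar measures of $\C^*$ and $\C$. By Fubini's theorem, a bounded $N$-invariant function on $X$ is therefore given a.e.\ by a bounded Borel function $F(\xi,\lambda)$ such that
\begin{equation}\label{e:F}
F(\gamma\xi,\gamma'(\xi)\lambda)=F(\xi,\lambda)\quad\text{a.e., for each }\gamma\in\G .
\end{equation}
We must show that $F$ is constant a.e.

Convolution in $\lambda$ preserves \eqref{e:F}. Using an approximate identity in $C_c(\C^*)$, we may thus assume that $F$ is continuous in $\lambda$. Then \eqref{e:F} holds for all $\gamma$, all $\lambda$, and all $\xi$ in a $\G$-invariant $\nu$-conull set $\Lambda_0\subset\C$.

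Put $F_\xi=F(\xi,\cdot)\in C(\C^*)$, and let $\dist$ be a bounded metric on the separable space $C(\C^*)$ inducing locally uniform convergence. Apply the differentiation theorem for Radon measures \cite[Corollary 2.14]{Ma} to the functions $\zeta\mapsto\dist(F_\zeta,\Phi)$, with $\Phi$ in a countable dense set. This shows that $\nu$-a.e.\ $\xi$ satisfies
\begin{equation}\label{e:dens}
\lim_{r\to0}\frac1{\nu(D(\xi,r))}\int_{D(\xi,r)}\dist(F_\zeta,F_\xi)\,d\nu(\zeta)=0 .
\end{equation}
Fix a radial point $\xi\in\C$ satisfying \eqref{e:dens}, and take $g,\gamma_k,r_k,h_k$ from Lemma \ref{zoom}. Define $\mu(E)=\nu(gE)$. The measure $\mu$ has support $g^{-1}\Lambda$ and is quasi-invariant under $g^{-1}\G g$.

\medskip
\noindent{\bf Claim (1).} After passing to a subsequence, $F_{h_kz}\to F_\xi$ for $\mu$-a.e.\ $z$.

Fix $R>0$; implied constants may depend on $R$, $g$ and $\xi$. For large $k$ and $z\in D(0,R+2)$, we have $\|\gamma_k'(gz)\|=\|h_k'(z)\|/\|g'(z)\|\asymp r_k$. So by \eqref{e:conf},
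\[
\nu(h_kE)\asymp r_k^\delta\,\mu(E)\quad\text{for all Borel }E\subset D(0,R+2).
\]
For large $k$, the disc $D_k:=D(\xi,(R+1)r_k)$ contains $h_kD(0,R)$ and is contained in $h_kD(0,R+2)$. Hence $\nu(D_k)\ll r_k^\delta$, and
\[
\int_{D(0,R)}\dist(F_{h_kz},F_\xi)\,d\mu(z)\ll\frac1{\nu(D_k)}\int_{D_k}\dist(F_\zeta,F_\xi)\,d\nu(\zeta).
\]
The right side tends to $0$ by \eqref{e:dens}. As $R$ is arbitrary, the claim follows.

\medskip
\noindent{\bf Claim (2).} The function $F_\xi$ is constant.

Consider the closed subgroup
\[
P=\{\kappa\in\C^*:F_\xi(\kappa\lambda)=F_\xi(\lambda)\text{ for all }\lambda\in\C^*\}.
\]
As $\G$ is non-elementary, some $\gamma\in\G$ does not fix $g(\infty)$. Put $h=g^{-1}\gamma g$, so that $h'(z)=(cz+d)^{-2}$ with $c\ne0$. For $\mu$-a.e.\ $z$, both $z$ and $hz$ lie in $\C\cap g^{-1}\Lambda_0$ and satisfy Claim (1). The element $h_khh_k^{-1}=\gamma_k\gamma\gamma_k^{-1}$ belongs to $\G$. It maps $h_kz$ to $h_khz$ with derivative
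\[
\kappa_k=\frac{h_k'(hz)}{h_k'(z)}\,h'(z)\longrightarrow h'(z).
\]
By \eqref{e:F}, $F_{h_khz}(\kappa_k\lambda)=F_{h_kz}(\lambda)$ for all $\lambda$. Letting $k\to\infty$, we get $h'(z)\in P$.

Since $P$ is closed, it contains $h'(z)$ for every $z\in g^{-1}\Lambda$ other than $\infty$ and $-d/c$. Away from these two points, $h'$ is a local diffeomorphism. Therefore $\dim P\ge\dim\Lambda>1$. A proper closed subgroup of $\C^*$ is a Lie subgroup of dimension at most one, so $P=\C^*$. This proves the claim.

\medskip
Claim (2) applies to $\nu$-a.e.\ $\xi$. So $F$ is a.e.\ a function of the first variable alone, and this function is $\G$-invariant by \eqref{e:F}. Fixing one $\xi$ as above, Claim (1) then gives $F_{gz}=F_{h_kz}\to F_\xi$ for $\mu$-a.e.\ $z$. Hence $F$ is constant a.e.
\end{proof}

\section{The case $\delta=1$ and groups of divergence type}\label{s:more}

By Proposition \ref{inv}, each part of Theorem \ref{more} follows from \eqref{e:sub} and $N$-ergodicity.

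\subsection{The case $\delta=1$}
Let $\G$ be convex cocompact and Zariski dense with $\delta=1$. The length measure $\mathcal H^1$ of $\Lambda$ is then finite, and $\Lambda$ meets each small spherical disc of radius $r$ centered on $\Lambda$ in length $\asymp r$ \cite{Su}. The next lemma, and its use together with Besicovitch's projection theorem, are taken from Dufloux \cite{Du}. We include a brief proof.

\begin{lem}\label{unrect}
The set $\Lambda$ is purely unrectifiable, i.e., it meets every Lipschitz curve in a set of length zero.
\end{lem}

\begin{proof}
Otherwise $\Lambda$ has an approximate tangent line $\xi+L$ at some $\xi\in\Lambda\cap\C$, by \cite[Theorems 6.2 and 15.19]{Ma}. The lower bound for the length of $\Lambda$ in discs makes it a true tangent: the distance from $\zeta-\xi$ to $L$ is $o(|\zeta-\xi|)$ as $\zeta\to\xi$ in $\Lambda$. Apply Lemma \ref{zoom} at $\xi$. For $z\in\C\cap g^{-1}\Lambda$ we have $h_kz\in\Lambda$, so $z=\lim(h_kz-\xi)/r_k\in L$. Thus $\Lambda$ lies in a circle. This circle is $\G$-invariant, contrary to Zariski density.
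\end{proof}

\begin{proof}[Proof of Theorem \ref{more}(1)]
In view of Theorem \ref{Nerg}, it suffices to prove \eqref{e:sub}. Let $\Omega=\{\G g:g^\pm\in\Lambda\}$, a compact $MA$-invariant set.

We first show that $\mBR(\Omega U)=0$. Fix $g$ with $g^-\in\Lambda$, and put
\[
\Lambda_g=\{z\in\C:(gn_z)^+=g(1/z)\in\Lambda\}.
\]
By \eqref{e:conj}, $\G gn_zm_\theta\in\Omega U$ if and only if the line $z+\R e^{-i\theta}$ meets $\Lambda_g$. By Lemma \ref{unrect}, $\Lambda_g$ is a countable union of compact purely unrectifiable sets of finite length. Besicovitch's theorem \cite[Theorem 18.1]{Ma} says that almost every orthogonal projection of such a set has length zero. Hence $\G gn_zm_\theta\notin\Omega U$ for a.e.\ $(z,\theta)$. Since $\mBR$ is $MN$-invariant, Fubini's theorem gives $\mBR(\Omega U)=0$.

Now let $B\subset\Omega_{\BR}$ be compact, and write $N_R=\{n_z:|z|\le R\}$. As $\Lambda$ has more than one point, the sets $\Lambda_g$ all meet a fixed disc when $g$ ranges over a compact set. So $B\subset\Omega N_R$ for some $R$. For $T=e^s$, \eqref{e:conj} and \eqref{e:scale} give
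\[
T^{-1}\mBR(BU_T)=\mBR(Ba_{-s}U_1)\le\mBR(\Omega N_{R/T}U_1).
\]
As $T\to\infty$, the compact sets $\Omega N_{R/T}U_1$ decrease to the null set $\Omega U_1$. This proves \eqref{e:sub}.
\end{proof}

\subsection{Groups of divergence type}

\begin{proof}[Proof of Theorem \ref{more}(2)]
For $\G$ of divergence type, $\nu$ has no atoms and is carried by the radial points \cite[Theorem 1.7 and Corollary 1.8]{Ro}. For any non-elementary group, $\dim\Lambda\ge\delta$ \cite{BJ}. So \eqref{e:hyp} holds, and Section \ref{s:N} gives $N$-ergodicity. It remains to prove \eqref{e:sub}.

Let $W\subset X$ be a wandering Borel set, meaning that the sets $Wu_j$, $j\in\mathbb Z$, are pairwise disjoint. For $Q\subset X$ compact and $k\in\mathbb N$, the sets $(W\cap Qa_k)u_j$ with $0\le j\le e^k$ are disjoint subsets of $QU_1a_k$. By \eqref{e:scale},
\[
\mBR(W\cap Qa_k)\le e^{(1-\delta)k}\,\mBR(QU_1).
\]
By the Borel-Cantelli lemma, a.e.\ $x\in W$ has $xa_{-k}\in Q$ for only finitely many $k$. As $Q$ is arbitrary, $g^-$ is not radial for a.e.\ $\G g\in W$. Hence $W$ is null.

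Given a compact set $B$, put $E=BU_1$ and $E_n=\bigcup_{j=0}^nEu_j$. Then
\[
\mBR(E_n)-\mBR(E_{n-1})=\mBR\Bigl(E\smallsetminus\bigcup_{j=1}^nEu_{-j}\Bigr).
\]
The sets on the right decrease to a wandering set, so these differences tend to $0$, and $\mBR(E_n)=o(n)$. Since $BU_n\subset E_{2n}u_{-n}$, we obtain \eqref{e:sub}.
\end{proof}

\begin{remark}
The higher dimensional form of Theorem \ref{main} (\cite{MO}, \cite{MS}) follows in the same way. Let $\G<\operatorname{SO}^\circ(d+1,1)$ be Zariski dense and convex cocompact, so that $N=\R^d$ and $M=\operatorname{SO}(d)$. Let $U<N$ be a subspace of dimension $k\ge1$ with $\delta>d-k$. Lemma \ref{growth} becomes $\mBR(BU_T)=O(T^{d-\delta})=o(T^k)$.

In the Key Lemma, take $\phi=(\pi(w)-1)^k\psi$, and average against the $T$-dilate of a smooth probability density on $U_1$, whose Fourier transform decays rapidly. The unit vectors whose projection to $U$ has length at most $r$ form a set of measure $O(r^k)$. So the bound $2/(T|\eta|)$ for the mean over $M$ becomes $O((T|\eta|)^{-k})$. Since $|e^{iw\cdot\eta}-1|^{2k}\le(2|w||\eta|)^k$, the lemma holds with right side $O(T^{-k})$.

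The proof of Proposition \ref{inv} then shows that, for a.e.\ $x$, the bounded sequence $j\mapsto f(xn_{jw})$ has vanishing $k$-th differences, and is therefore constant. One concludes by the $N$-ergodicity proved in \cite{Wi}.
\end{remark}

\end{document}
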